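\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\rec}{\mathsf{rec}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{Defi}[theorem]{Definition}

\title{Average-Case Hardness of Finding Near Ground States\\ of $p$-spin Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
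We study the problem of finding a near ground state of a pure $p$-spin model with $p\ge3$. The known lower bounds rest on the Overlap Gap Property and cover only stable algorithms. We give reductions, which cover all algorithms. On the sphere, an algorithm that comes within an additive error $\Delta\ge\log N$ of the ground state energy can be converted, at the cost of a factor $e^{O(\Delta)}$ in time, into one that solves tensor PCA at every signal strength above the information-theoretic threshold. Hence no polynomial time algorithm finds the ground state, assuming the hypergraphic planted clique conjecture. If tensor PCA requires exponential time at constant signal strength, then so does finding a $(1-\epsilon)$-approximate ground state. The latter assumption is also necessary, since we show that the two problems have the same time exponent. On the binary cube we prove the reduction with an explicit loss in the exponent. The loss vanishes as $p\to\infty$, and in this limit the two exponents again coincide.
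\end{abstract}

\section{Introduction}
Fix $p\ge3$. For a tensor $B\in(\R^N)^{\otimes p}$ and a vector $u\in\R^N$ write
\[
B(u)\triangleq\langle B,u^{\otimes p}\rangle=\sum_{1\le i_1,\ldots,i_p\le N}B_{i_1,\ldots,i_p}u_{i_1}\cdots u_{i_p}.
\]
Let $A$ be a tensor with i.i.d.\ $\mathcal N(0,N^{-(p-1)})$ entries. The ground state problem of the $p$-spin model is to maximize $A(\sigma)$ over the cube or the sphere,
\[
\calB_N\triangleq\{-1,1\}^N,\qquad \calS_N\triangleq\{\sigma\in\R^N:\norm{\sigma}_2^2=N\}.
\]
(Minimizing is equivalent.) After division by $N$, the two maxima converge in probability to constants $\eta_p$ and $E_p$ respectively \cite{AC17,ABC13}.

The best known polynomial time algorithms \cite{Sub21,Mon19,EMS21} stop at an explicit threshold, usually called $\mathsf{ALG}$. On the sphere it equals $2\sqrt{(p-1)/p}<E_p$. On the cube it is known to be below $\eta_p$ for even $p\ge4$. Gamarnik and Jagannath~\cite{GJ21} traced the failure of Approximate Message Passing (AMP) in these models to the Overlap Gap Property (OGP). They ended by asking whether the problem is hard in the formal average-case sense, that is, for every polynomial time algorithm. Their lower bound has since been strengthened a great deal, but, as far as we know, always for a restricted class of algorithms.

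Here we prove lower bounds for all algorithms. Some complexity assumption is unavoidable for this. Ours concern \emph{tensor PCA}~\cite{RM14}, the problem of recovering a vector $x$ from
\begin{equation}\label{eq:spiked}
Y=A+\lambda N^{1-p}x^{\otimes p}.
\end{equation}
Recovery on the sphere is statistically possible once $\lambda$ exceeds a constant $\lambda_p$. The known polynomial time algorithms need $\lambda$ of order $N^{(p-2)/4}$, and for constant $\lambda$ all known algorithms take exponential time. Our results, stated precisely in Section~\ref{sec:main}, are as follows.

\begin{enumerate}
\item On the sphere, for every $p\ge3$, an algorithm reaching energy $NE_p-\Delta$ solves tensor PCA at every $\lambda>\lambda_p$ with $e^{O(\Delta)}$ calls. This holds at all scales $\log N\le\Delta\le\epsilon_0N$. At the smallest scale it shows that a polynomial time ground state algorithm would refute the hypergraphic planted clique conjecture. At the largest scale it shows that a $(1-\epsilon)$-approximation takes exponential time if tensor PCA does.
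\item On the cube, an algorithm reaching energy $uN$ solves tensor PCA at large constant $\lambda$ with roughly $\exp(N(\log2-u^2/2))$ calls. At $u=\eta_p$ this exponent tends to zero as $p\to\infty$.
\item There are reductions in the opposite direction. Finding near ground states and solving tensor PCA at its threshold have exactly the same time exponent, on the sphere for every $p\ge3$, and on the cube as $p\to\infty$.
\end{enumerate}

The optimization algorithm is treated as a black box. It is only assumed to succeed on pure noise, and only with small probability. In particular, subject to our assumptions, the results cover AMP with polynomially many iterations, with no truncation and with any efficient rounding, all of which were left open in~\cite{GJ21}.

The results have two limitations. They give hardness in a fixed neighborhood of the ground state energy, as in~\cite{GJ21}, and not all the way down to $\mathsf{ALG}$. On the cube with a given small $p$, they give hardness only if the time exponent of tensor PCA exceeds an explicit positive number.

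\subsubsection*{Proof of the main results. Outline}
Given $Y$, add fresh noise until the signal strength drops to a chosen level $\beta$, and run the optimization algorithm. By a Gaussian change of measure, the probability that its output lands near $x$ is the expectation, under pure noise, of a partition function restricted to a neighborhood of the output. We call this partition function the \emph{weight} of the output. If every near ground state has weight at least $\delta$, then the algorithm finds $x$ with probability of order $\delta$, whichever near ground state it prefers. Reverse hypercontractivity shows that about $\delta^{-O(1)}$ repetitions with the same $Y$ suffice.

On the cube, the output point alone contributes $2^{-N}e^{u^2N/2}$ to its weight, and the proof is short. On the sphere we need a bound with no exponential loss. This is our main technical result, Theorem~\ref{thm:weight}: at $\beta=\lambda_p$, \emph{every} point with energy at least $NE_p-\Delta$ has weight $e^{-O(\Delta)}$. We show that such a point is close to a high local maximum, and we integrate over a band around that maximum. The entropy of the band cancels its energy exactly. The remaining factor is a high temperature partition function with a sub-Gaussian lower tail on the logarithmic scale. A Kac--Rice bound, accurate to a polynomial factor, makes the estimate hold at all high local maxima at once.

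\subsubsection*{Prior results on hardness and on planting}
The OGP argument of~\cite{GJ21} was extended to low-degree polynomials, shallow circuits and Langevin dynamics by Gamarnik, Jagannath and Wein~\cite{GJW24}. Huang and Sellke proved that $\mathsf{ALG}$ is the exact threshold for Lipschitz algorithms~\cite{HS22}, and that polynomials of degree $o(N)$ cannot find near ground states~\cite{HS25}. These results are unconditional, but they require stability under perturbations of the input. The OGP alone does not imply hardness, as Li and Schramm showed for shortest paths~\cite{LS25}.

Reductions are known for the exact computation of spin glass partition functions~\cite{GK21}. Vafa and Vaikuntanathan~\cite{VV25} reduced lattice problems to number partitioning and to the symmetric perceptron with vanishing margin. These arguments rely on the high precision demanded of a solution. There is also a large theory of reductions between planted problems \cite{MW15,BBH18,BB20,BH26}, in which both the source and the target contain a signal.

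Comparing a random model with its planted version is a standard device~\cite{ACO08}. Juels and Peinado~\cite{JP00} for cliques, and Vyas~\cite{Vya18} for $k$-SAT, used it to turn an algorithm for the planted model into one for the unplanted model. Our converse reductions follow that idea, while the hardness results go the other way. The closest work on the statistical side is by Jagannath, Lopatto and Miolane~\cite{JLM20}. They proved that the maximizer of $Y$ on the sphere begins to correlate with $x$ exactly at $\lambda_p$. This coincidence is the reason our cancellation is exact. It does not by itself give a reduction, because for $\lambda>\lambda_p$ the laws of $Y$ and $A$ are asymptotically singular, and an algorithm designed for $A$ may fail on $Y$. The use of bands around critical points comes from Subag's description of the Gibbs measure~\cite{Sub17}.

Section~\ref{sec:formalism} defines the two computational problems, and Section~\ref{sec:main} states the conjectures and the main results. Section~\ref{sec:prelim} collects preliminary results. The weight bound is proved in Section~\ref{sec:weight}, and the reductions from tensor PCA in Section~\ref{sec:proof}. Section~\ref{sec:clique} treats planted cliques, Section~\ref{sec:converse} proves the converse reductions, and Section~\ref{sec:open} lists open questions.

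\section{Optimization and recovery formalism}\label{sec:formalism}
We write $R(u,v)=\langle u,v\rangle/N$. The symbol $\calX_N$ stands for $\calB_N$ or $\calS_N$, and integrals over a cube or a sphere are with respect to the uniform probability measure. An event holds with high probability (w.h.p.) if its probability tends to one. Constants $c,C>0$ do not depend on $N$ and may change from line to line, and $N$ is always assumed to be large.

Algorithms are randomized. As is customary for reductions with Gaussian inputs, they perform real arithmetic and draw standard Gaussian variables at unit cost. An algorithm with running time $T$ stops after $T$ steps on every input and returns a point of $\calX_N$.

Let $\pr_{\lambda,x}$ be the law of the tensor \eqref{eq:spiked}, and let $\pr_0$ be the law of $A$. For $x,\sigma\in\calS_N$ we have $A(\sigma)\sim\mathcal N(0,N)$ and
\begin{equation}\label{eq:LR}
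Y(\sigma)=A(\sigma)+\lambda NR(\sigma,x)^p,\qquad
\frac{d\pr_{\lambda,x}}{d\pr_0}(B)=\exp\Big(\lambda B(x)-\frac{\lambda^2N}{2}\Big).
\end{equation}

\begin{Defi}
Let $\lambda>0$ and $\rho\in(0,1)$. An algorithm achieves \emph{$(\lambda,\rho)$-recovery} on $\calX_N$ if its output $\hat x$ satisfies
\[
\inf_{x\in\calX_N}\pr_{\lambda,x}\big(R(\hat x,x)^p\ge\rho^p\big)\to1.
\]
The exponent $\rec^{\calX}_p(\lambda,\rho)\in[0,\infty]$ is the infimum of those $c>0$ for which this can be done in time $e^{cN}$. For $\epsilon\in(0,1)$, the exponent $\opt^{\calS}_p(\epsilon)$ is the infimum of those $c>0$ for which an algorithm with running time $e^{cN}$ finds w.h.p.\ a point $\sigma\in\calS_N$ with $A(\sigma)\ge(1-\epsilon)E_pN$. The exponent $\opt^{\calB}_p(\epsilon)$ is defined in the same way with $\calB_N$ and $\eta_p$.
\end{Defi}

We now introduce the constants of the spherical model. Let $q=q_p\in(0,1)$ solve
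\begin{equation}\label{eq:q}
-\log(1-q)-q=\frac{q^2}{p(1-q)}.
\end{equation}
In terms of $z=(1-q)/q$ this reads $h(z)=1/p$, where
\begin{equation}\label{eq:h}
h(z)=z(1+z)\log(1+1/z)-z=\int_0^1\frac{z(1-t)}{z+t}\,dt .
\end{equation}
Since $h$ increases from $0$ to $1/2$, there is exactly one solution for $p\ge3$, and there is none for $p=2$. Put
\[
\lambda_p=\frac1{\sqrt{pq^{p-2}(1-q)}},\qquad E_p=\frac{q+p(1-q)}{\sqrt{p(1-q)}}.
\]
The function $t\mapsto\lambda^2t^p+\log(1-t)+t$ is nonpositive on $[0,1)$ exactly when $\lambda\le\lambda_p$. Let $q_*(\lambda)$ be its maximizer for $\lambda\ne\lambda_p$. Then $q_*(\lambda)=0$ for $\lambda<\lambda_p$, and $q_*(\lambda)\downarrow q$ as $\lambda\downarrow\lambda_p$. We will use the following two known results. The formula for $E_p$ above is the one in \cite[Theorem~1.2]{JLM20}.

\begin{theorem}[\cite{ABC13,SZ17}]\label{thm:GS}
There is $C$ such that $|\max_{\calS_N}A-NE_p|\le C\log N$ w.h.p.
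\end{theorem}

\begin{theorem}[\cite{LML17,JLM20}]\label{thm:JLM}
Let $\lambda\ne\lambda_p$, let $x$ be uniform on $\calS_N$, and let $Y$ be given by \eqref{eq:spiked}. The posterior mean $M=\E[(x/\sqrt N)^{\otimes p}\mid Y]$ satisfies $\E\norm M_2^2\to q_*(\lambda)^p$. A maximizer $\sigma^*$ of $Y$ on $\calS_N$ satisfies $|R(\sigma^*,x)|\to\sqrt{q_*(\lambda)}$ in probability.
\end{theorem}

Thus $\sqrt q$ is the best possible overlap just above the threshold. For the cube put $\lambda_\infty=\sqrt{2\log2}$. A union bound gives $\max_{\calB_N}A\le\lambda_\infty N$ w.h.p., so $\eta_p\le\lambda_\infty$. It is known \cite{Tal00,GJK23} that
\begin{equation}\label{eq:REM}
\lim_{p\to\infty}\eta_p=\lambda_\infty.
\end{equation}

\section{The hardness conjectures and the main results}\label{sec:main}
In the hypergraphic planted clique problem we are given a $p$-uniform hypergraph on $n$ vertices. Under the null hypothesis each hyperedge is present independently with probability $1/2$. Under the alternative, all hyperedges inside a random set of $k$ vertices are added.

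\begin{conjecture}\label{conj:HPC}
For some $\alpha\in(1/p,1)$ and $k=\lceil n^\alpha\rceil$, no polynomial time test distinguishes the two hypotheses with error probabilities tending to zero.
\end{conjecture}

The usual form of this conjecture~\cite{LZ20} is stronger, as it asserts the same for every $\alpha<1/2$. The next two conjectures say that tensor PCA at constant signal strength requires exponential time.

\begin{conjecture}\label{conj:sphere}
There exist $\lambda>\lambda_p$ and $\rho<\sqrt q$ with $\rec_p^{\calS}(\lambda,\rho)>0$.
\end{conjecture}

\begin{conjecture}\label{conj:cube}
There exist $\lambda>\lambda_\infty$ and $\rho<1$ with $\liminf_{p\to\infty}\rec_p^{\calB}(\lambda,\rho)>0$.
\end{conjecture}

Up to logarithmic factors in the exponent, the best known algorithms for tensor PCA take time $\exp(N\lambda^{-4/(p-2)})$ \cite{WEM19,KX25}. This trade-off is conjectured to be optimal, and it matches the low-degree lower bound~\cite{KWB19}. The same evidence supports the uniformity in $p$ in Conjecture~\ref{conj:cube}. Indeed, the degree-$D$ likelihood ratio has squared norm $\sum_{j\le D}(\lambda^2N)^j\,\E R(x,x')^{pj}/j!$, with $x,x'$ independent and uniform. For every $p\ge4$ this is at most its value at $p=4$, which is bounded for $D\le c(\lambda)N$.

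The next three theorems are unconditional.

\begin{theorem}\label{thm:sphere}
Let $p\ge3$, $\lambda>\lambda_p$ and $0<\rho<\sqrt q$. There exist $\epsilon_0,c,C>0$ with the following property. Let $\Delta=\Delta_N\in[\log N,\epsilon_0N]$ be given, and suppose that an algorithm with running time $T$ returns $\sigma\in\calS_N$ with
\[
\pr\big(A(\sigma)\ge NE_p-\Delta\big)\ge e^{-\Delta}.
\]
Then $(\lambda,\rho)$-recovery on $\calS_N$ can be achieved in time $Te^{C\Delta}$. There is also a test with this running time which accepts w.h.p.\ under $\pr_{\lambda,x}$, uniformly in $x\in\calS_N$, and accepts with probability at most $e^{-cN}$ under $\pr_0$.
\end{theorem}

\begin{theorem}\label{thm:cube}
Let $p\ge3$, $0<u\le\lambda_\infty<\lambda$, and let $\rho>0$ satisfy $\rho^p<1-\lambda_\infty/\lambda$. Suppose that an algorithm with running time $T$ returns $\sigma\in\calB_N$ with $\pr(A(\sigma)\ge uN)\ge e^{-o(N)}$. Then $(\lambda,\rho)$-recovery on $\calB_N$ can be achieved in time $Te^{cN}$, for every
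\begin{equation}\label{eq:loss}
c>\frac{\log2-u^2/2}{1-u^2/\lambda^2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:equiv}
For every $p\ge3$,
\begin{equation}\label{eq:equiv-sphere}
\sup_{\epsilon>0}\ \opt_p^{\calS}(\epsilon)=\sup_{\lambda>\lambda_p,\ \rho<\sqrt q}\ \rec_p^{\calS}(\lambda,\rho).
\end{equation}
On the cube,
\begin{equation}\label{eq:equiv-cube}
\sup_{\epsilon>0}\ \liminf_{p\to\infty}\ \opt_p^{\calB}(\epsilon)=\sup_{\lambda>\lambda_\infty,\ \rho<1}\ \liminf_{p\to\infty}\ \rec_p^{\calB}(\lambda,\rho).
\end{equation}
\end{theorem}

\begin{coro}\label{cor:main}
Let $p\ge3$ in parts (a) and (b).
\begin{enumerate}
\item[(a)] Assume Conjecture~\ref{conj:HPC}, and fix any $K\ge0$. No polynomial time algorithm finds $\sigma\in\calS_N$ with $A(\sigma)\ge\max_{\calS_N}A-K\log N$ with probability bounded away from zero.
\item[(b)] Conjecture~\ref{conj:sphere} holds if and only if there exist $\epsilon,c>0$ such that no algorithm with running time $e^{cN}$ finds w.h.p.\ a point $\sigma\in\calS_N$ with $A(\sigma)\ge(1-\epsilon)E_pN$.
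\item[(c)] Conjecture~\ref{conj:cube} holds if and only if there exist $\epsilon,c>0$ such that, for all large $p$, no algorithm with running time $e^{cN}$ finds w.h.p.\ a point $\sigma\in\calB_N$ with $A(\sigma)\ge(1-\epsilon)\eta_pN$.
\end{enumerate}
\end{coro}

Parts (b) and (c) are immediate from Theorem~\ref{thm:equiv}. Part (a) is proved in Section~\ref{sec:clique}.

Theorem~\ref{thm:sphere} also applies between the scales in (a) and (b). For example, if recovery requires time $\exp(N^{1-o(1)})$, then no polynomial time algorithm achieves the ratio $1-N^{-\delta}$, for any $\delta>0$.

Theorem~\ref{thm:cube} has content at all energies, because the right side of \eqref{eq:loss} is less than $\log2$ for every $u>0$. Thus reaching any fixed fraction of $\eta_p$ in polynomial time for all large $p$ would solve tensor PCA in time $2^{(1-\gamma)N}$, with $\gamma>0$ independent of $p$. The loss at the ground state is already small for $p=4$. The numerical value $\eta_4\approx1.167$ from~\cite{MH22} gives $\log2-\eta_4^2/2\approx0.012$.

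\section{Preliminary technical results}\label{sec:prelim}
We will use the standard net bound on the operator norm, see for example \cite[Section~4]{GJ21}. There is $K=K(p)$ such that a tensor $G$ of order at most $p$ and dimension at most $N$, with i.i.d.\ standard Gaussian entries, satisfies
\begin{equation}\label{eq:op}
\pr\big(\norm G_{\rm op}>K\sqrt N\big)\le e^{-N}.
\end{equation}
Hence, with probability at least $1-e^{-N}$,
\begin{equation}\label{eq:lip}
|A(\sigma)|\le KN,\qquad|A(\sigma)-A(\sigma')|\le pK\sqrt N\norm{\sigma-\sigma'}_2\qquad\text{for all }\sigma,\sigma'\in\calS_N.
\end{equation}

The first lemma says that a rare event can be produced by repeatedly adding noise to one typical tensor.

\begin{lemma}\label{lem:amplify}
Fix $\theta\in(0,1)$ and $0<r<1-\theta^2$, and put $s=(1-r)/\theta^2-1>0$. Consider a randomized trial which on input $B$ succeeds with probability $\phi(B)$, where $\E\phi(A)\ge\delta>0$. Let $L\ge N^2\delta^{-1/r}$, and let $Z_1,\ldots,Z_L$ be independent copies of $A$. Run the trial independently on the inputs $\theta A+\sqrt{1-\theta^2}Z_j$. The probability that all runs fail is at most $N^{-s}+e^{-N}$.
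\end{lemma}

\begin{proof}
Let $\psi(A)=\E[\phi(\theta A+\sqrt{1-\theta^2}Z_1)\mid A]$. Borell's reverse hypercontractive inequality~\cite{Bor82} states that $(\E\psi^{-s})^{-1/s}\ge(\E\phi^r)^{1/r}$ whenever $\theta^2\le(1-r)/(1+s)$. Since $\phi^r\ge\phi$, we get $\E\psi^{-s}\le\delta^{-s/r}$. By Markov's inequality, $\psi(A)\ge\delta^{1/r}/N$ with probability at least $1-N^{-s}$. Given such an $A$, the runs are independent and all fail with probability at most $e^{-N}$.
\end{proof}

Define the \emph{weight} of a point $\sigma\in\calX_N$ by
\[
\calW_{\beta,\rho}(\sigma)\triangleq\int_{\calX_N}\mathbf 1\{R(\sigma,y)\ge\rho\}\exp\Big(\beta A(y)-\frac{\beta^2N}2\Big)\,dy .
\]

\begin{prop}\label{prop:list}
Fix $0<\beta<\lambda$, $\rho\in(0,1]$ and $0<r<1-\beta^2/\lambda^2$. Suppose that on input $A$ an algorithm returns $\sigma\in\calX_N$ with $\E\calW_{\beta,\rho}(\sigma)\ge\delta>0$. Let $L=\lceil N^2\delta^{-1/r}\rceil$. Then from $Y\sim\pr_{\lambda,x}$ one can compute a list of $L$ points of $\calX_N$ which w.h.p., uniformly in $x\in\calX_N$, contains a point $\sigma'$ with $R(\sigma',x)\ge\rho$. The computation uses $L$ calls to the algorithm and $LN^{O(1)}$ further steps.
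\end{prop}

\begin{proof}
We first symmetrize the algorithm. On the sphere let $O$ be a Haar orthogonal matrix. On the cube let $O$ be diagonal with uniform independent signs. Apply $O$ to every index of the input, run the algorithm, and apply $O^{-1}$ to its output. Call the result $\tilde\sigma$. If the input has law $\pr_{\beta,x}$, then given $O$ the algorithm sees a tensor with law $\pr_{\beta,y}$, where $y=Ox$ is uniform on $\calX_N$. By \eqref{eq:LR}, for every $x$,
\[
\pr_{\beta,x}\big(R(\tilde\sigma,x)\ge\rho\big)=\int\pr_{\beta,y}\big(R(\sigma,y)\ge\rho\big)\,dy=\E\calW_{\beta,\rho}(\sigma)\ge\delta.
\]
Now let $\theta=\beta/\lambda$ and compute $\tilde\sigma$ on each of the $L$ inputs
\[
\theta Y+\sqrt{1-\theta^2}Z_j=\big(\theta A+\sqrt{1-\theta^2}Z_j\big)+\beta N^{1-p}x^{\otimes p}.
\]
Apply Lemma~\ref{lem:amplify}, with $\phi(B)$ the probability that $R(\tilde\sigma,x)\ge\rho$ on input $B+\beta N^{1-p}x^{\otimes p}$.
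\end{proof}

The remaining two lemmas are needed for the sphere. By a GOE matrix we mean a symmetric matrix with independent centered Gaussian entries, of variance $2$ on the diagonal and $1$ above it. The generating function in the next proof is due to K\"osters~\cite{Kos08}.

\begin{lemma}\label{lem:det}
Let $W$ be an $n\times n$ GOE matrix. For all $s\in\R$ and $b\in(0,1)$,
\[
\E\det(W-sI)^2\le n!\,b^{-n}(1-b)^{-5/2}\exp\Big(\frac{s^2b}{1+b}\Big).
\]
\end{lemma}

\begin{proof}
By the tridiagonal model~\cite{DE02}, $\det(sI-W)$ has the law of $D_n$, where $D_{-1}=0$, $D_0=1$ and $D_k=(s-a_k)D_{k-1}-\chi^2_{k-1}D_{k-2}$. Here the $a_k\sim\mathcal N(0,2)$ and the chi-squared variables are all independent. Put $F_k=\E D_k^2$ and $H_k=\E D_kD_{k-1}$. Then
\[
F_k=(s^2+2)F_{k-1}-2s(k-1)H_{k-1}+(k^2-1)F_{k-2},\qquad H_k=sF_{k-1}-(k-1)H_{k-1}.
\]
For the formal series $F(t)=\sum_{k\ge0}F_kt^k/k!$ and $H(t)=\sum_{k\ge0}H_{k+1}t^k/k!$, these recursions become
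\[
(1-t^2)F'=(s^2+2+3t)F-2stH,\qquad (1+t)H=sF.
\]
The solution with $F(0)=1$ is
\[
F(t)=(1-t)^{-5/2}(1+t)^{-1/2}\exp\big(s^2t/(1+t)\big).
\]
It is analytic in the unit disc and has nonnegative coefficients, so $F_nb^n/n!\le F(b)$.
\end{proof}

The proof of the next lemma is Talagrand's argument for the lower tail at high temperature \cite[Section~2.2]{Tal03}.

\begin{lemma}\label{lem:tail}
Fix $\kappa<1/2$. Let $g$ be a centered Gaussian polynomial on the unit sphere of $\R^{N-1}$ with covariance $N\zeta(\langle v,v'\rangle)$, where $\zeta(1)=\kappa$ and $|\zeta(t)|\le\kappa t^2$. Let $Z=\int\exp(g(v)-\kappa N/2)\,dv$. There is $C=C(\kappa)$ such that
\[
\pr(Z<e^{-\tau})\le Ce^{-\tau^2/C}\qquad\text{for all }\tau>0.
\]
\end{lemma}

\begin{proof}
Write $g$ as a linear function of a standard Gaussian vector $\xi$. Then $\log Z$ is convex in $\xi$. Let $t$ be the inner product of two independent uniform points of the sphere. Direct computation gives
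\[
\E Z^2=\E e^{N\zeta(t)},\qquad\E\big[Z^2\norm{\nabla_\xi\log Z}_2^2\big]=\E\big[N\zeta(t)e^{N\zeta(t)}\big].
\]
The even moments of $t$ are at most those of $\mathcal N(0,1/(N-1))$. Since $\kappa<1/2$, both quantities are bounded by a constant $C_0$. The Paley--Zygmund inequality gives $\pr(Z\ge1/2)\ge1/(4C_0)$. Together with Markov's inequality, this shows that
\[
D=\big\{\xi:Z\ge1/2,\ \norm{\nabla_\xi\log Z}_2^2\le32C_0^2\big\}
\]
has probability at least $1/(8C_0)$. By convexity, $\log Z\ge-\log2-6C_0\,\mathrm{dist}(\xi,D)$ for every $\xi$. Gaussian concentration gives $\pr(\mathrm{dist}(\xi,D)\ge d)\le e^{-d^2/4}/\pr(D)$, and the claim follows.
\end{proof}

\section{The weight of a near ground state}\label{sec:weight}
In this section we work on the sphere and prove the following bound.

\begin{theorem}\label{thm:weight}
Let $p\ge3$ and $0<\rho<\sqrt q$, and put $C_1=2+\lambda_pq^{p/2}$. There is $\epsilon_1>0$ such that the following holds for all large $N$ and all $\Delta\in[\log N,\epsilon_1N]$. With probability at least $1-e^{-2\Delta}$, every $\sigma\in\calS_N$ with $A(\sigma)\ge NE_p-\Delta$ satisfies
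\[
\calW_{\lambda_p,\rho}(\sigma)\ge e^{-C_1\Delta}.
\]
\end{theorem}

We begin with the identities behind the cancellation. Write $\beta=\lambda_p$ and $E=E_p$, and put
\[
\ell=-\log(1-q),\quad b=(p-1)(1-q),\quad a=\frac q{1+b},\quad
\zeta(t)=\beta^2\sum_{k=2}^p\binom pkq^{p-k}(1-q)^kt^k,\quad\kappa=\zeta(1).
\]

\begin{lemma}\label{lem:constants}
We have
\begin{equation}\label{eq:identities}
\beta^2-\kappa=\beta q^{p/2}E=aE^2=\ell.
\end{equation}
Moreover $\kappa<1/2$, $b<1$ and $pE>2\sqrt{p(p-1)}$.
\end{lemma}

\begin{proof}
By \eqref{eq:q} and the definition of $\lambda_p$,
\[
\beta^2q^p=\frac{q^2}{p(1-q)}=\ell-q,\qquad\beta^2pq^{p-1}(1-q)=q.
\]
The sum of these two quantities is $\beta^2-\kappa$. Since $1+b=q+p(1-q)$, both $\beta q^{p/2}E$ and $aE^2$ equal $q(1+b)/(p(1-q))=\ell$. This proves \eqref{eq:identities}.

With $z=(1-q)/q$ we have
\[
\kappa=\frac{(1+z)^p-1-pz}{pz(1+z)}.
\]
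Recall that $h(z)=1/p$. By \eqref{eq:h}, both $h(z)$ and $z/h(z)$ are increasing, and
\[
h(0.6)>0.341,\qquad h(0.25)>0.252,\qquad h(0.15)>0.201.
\]
For $p=3$ we get $z<0.6$ and $\kappa=z(3+z)/(3+3z)<0.45$. For $p=4$ we get $z<0.25$ and $\kappa\le(6z+4z^2+z^3)/4<0.45$. For $p\ge5$ we get $z<0.15$, so $pz=z/h(z)<3/4$ and $\kappa\le(e^{pz}-1-pz)/(pz)<0.49$.

The coefficient of $t^2$ in $\zeta$ is $b/2$, so $b\le2\kappa<1$. Finally $E\sqrt{p/(p-1)}=b^{1/2}+b^{-1/2}>2$.
\end{proof}

Let $f(u)=A(\sqrt Nu)/\sqrt N$ for unit vectors $u$. Thus $f(u)=G(u)$ for a tensor $G$ with standard Gaussian entries. Fix $u$ and put $n=N-1$. Rotate $u$ to the first coordinate vector and group the entries of $G$ by the number of indices different from $1$. For unit $v\perp u$ and $w\in[0,1]$ this gives
\begin{equation}\label{eq:expand}
f\big(\sqrt{1-w}\,u+\sqrt w\,v\big)=\sum_{k=0}^p\binom pk^{1/2}(1-w)^{(p-k)/2}w^{k/2}f_{u,k}(v),
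\end{equation}
where the $f_{u,k}$ are independent centered Gaussian fields with covariances $\langle v,v'\rangle^k$. Here $f_{u,0}=f(u)$. The spherical gradient $\nabla f(u)\sim\mathcal N(0,pI_n)$ is given by $\langle\nabla f(u),v\rangle=\sqrt pf_{u,1}(v)$. Also $f_{u,2}(v)=\langle v,W_uv\rangle/\sqrt2$ for an $n\times n$ GOE matrix $W_u$, and the spherical Hessian of $f$ at $u$ is $\sqrt{p(p-1)}\,W_u-pf(u)I$.

\begin{lemma}\label{lem:KR}
Let $\calE(u)$ be the event that $(f_{u,k})_{k\ge2}$ lies in a given open, rotation invariant set, and let $\pr(\calE)$ be its probability for a fixed $u$. There is $C=C(p)$ such that, for every $t\ge0$,
\[
\E\#\{u:\nabla f(u)=0,\ f(u)\ge t,\ \calE(u)\}\le N^C\,\pr(\calE)^{1/2}\exp\Big(-\frac a2(t^2-NE^2)\Big).
\]
\end{lemma}

\begin{proof}
Let $\omega_N=2\pi^{N/2}/\Gamma(N/2)$ be the area of the unit sphere. We apply the Kac--Rice formula with weights \cite[Theorem~6.4]{AW09}, as in \cite{ABC13,Sub17}. By the independence in \eqref{eq:expand}, the expectation equals
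\[
\omega_N\Big(\frac{p-1}{2\pi}\Big)^{n/2}\int_t^\infty\frac{e^{-y^2/2}}{\sqrt{2\pi}}\,
\E\Big[\big|\det\big(W_u-y\sqrt{p/(p-1)}\,I\big)\big|\,\mathbf 1_{\calE(u)}\Big]dy.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:det}, the inner expectation is at most
\[
C\,\pr(\calE)^{1/2}\sqrt{n!}\;b^{-n/2}\exp\Big(\frac{p(1-q)y^2}{2(1+b)}\Big).
\]
Since $1-p(1-q)/(1+b)=a$, the whole expression is at most
\[
C\,\pr(\calE)^{1/2}\,\omega_N\sqrt{n!}\,\big(2\pi(1-q)\big)^{-n/2}e^{-at^2/2}.
\]
Stirling's formula gives $\omega_N\sqrt{n!}\le N^C(2\pi)^{N/2}$, and \eqref{eq:identities} gives $(1-q)^{-N/2}=e^{aNE^2/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
By Lemma~\ref{lem:constants} we can fix $\gamma>0$ with $pE-2\gamma>2\sqrt{p(p-1)}$. Call a unit vector $u$ \emph{steep} if
\[
\sqrt{p(p-1)}\,\lambda_{\max}(W_u)\le(pE-2\gamma)\sqrt N\qquad\text{and}\qquad\max_{3\le k\le p}\ \max_v|f_{u,k}(v)|\le K\sqrt N.
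\]
A fixed $u$ is steep with probability at least $1-e^{-cN}$. This follows from \eqref{eq:op}, the bound $\E\lambda_{\max}(W_u)\le2\sqrt N$, and Gaussian concentration. Next define
\[
g_u(v)=\beta\sqrt N\sum_{k=2}^p\binom pk^{1/2}q^{(p-k)/2}(1-q)^{k/2}f_{u,k}(v),\qquad Z_u=\int e^{g_u(v)-\kappa N/2}\,dv,
\]
where the integral is over unit vectors $v\perp u$. The field $g_u$ has covariance $N\zeta(\langle v,v'\rangle)$ and $\kappa<1/2$, so Lemma~\ref{lem:tail} applies to $Z_u$.

Let $w>0$ be a small constant, chosen below in terms of $p$ and $\rho$, and put $t_0=\sqrt NE-\Delta/\sqrt N$. Consider the event that
\begin{enumerate}
\item[(i)] the bounds \eqref{eq:lip} hold;
\item[(ii)] $\max f\le\sqrt N(E+\gamma w/4)$;
\item[(iii)] every critical point $u$ with $f(u)\ge t_0$ is steep;
\item[(iv)] every critical point $u$ with $f(u)\ge t_0$ satisfies $Z_u\ge e^{-\Delta}$.
\end{enumerate}
Lemma~\ref{lem:KR} with $\pr(\calE)=1$ shows that (ii) fails with probability at most $e^{-cN}$. Since $t_0^2-NE^2\ge-2E\Delta$, the same lemma bounds the probability that (iii) or (iv) fails by
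\[
N^Ce^{aE\Delta}\big(e^{-cN}+e^{-\Delta^2/C}\big).
\]
Take $\epsilon_1$ small enough, and in particular $\epsilon_1<\gamma w/2$. Because $\log N\le\Delta\le\epsilon_1N$, the total failure probability is then at most $e^{-2\Delta}$ for large $N$. Assume (i)--(iv), and let $\sigma$ satisfy $A(\sigma)\ge NE-\Delta$. Put $\bar\sigma=\sigma/\sqrt N$, so that $f(\bar\sigma)\ge t_0$.

\medskip\noindent\emph{Step 1: $\bar\sigma$ is close to a high critical point.}
The set $\{f\ge t_0\}$ is compact and semialgebraic, so it has finitely many connected components. Let $u$ maximize $f$ on the component containing $\bar\sigma$. Then $u$ is a local maximum of $f$ on the sphere and $f(u)\ge t_0$. Hence $f_{u,1}=0$ and $u$ is steep. By \eqref{eq:expand} and (ii), every unit vector $y$ with $\langle y,u\rangle=\sqrt{1-w}$ satisfies
\[
\frac{f(y)}{\sqrt N}\le(1-w)^{p/2}E+\frac{\gamma w}4+\frac w2(pE-2\gamma)+Cw^{3/2}\le E-\frac{3\gamma w}4+C'w^{3/2},
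\]
where $C,C'$ depend only on $p$. Choose $w$ so that $C'\sqrt w\le\gamma/4$ and $\sqrt{2w}\le\sqrt q-\rho$. Then $f(y)\le\sqrt N(E-\gamma w/2)<t_0$. The component therefore lies inside the cap $\{\langle y,u\rangle>\sqrt{1-w}\}$, and so $\norm{\bar\sigma-u}_2\le\sqrt{2w}$. It follows that every unit vector $y$ with $\langle y,u\rangle\ge\sqrt q$ has $\langle y,\bar\sigma\rangle\ge\rho$.

\medskip\noindent\emph{Step 2: integration over a band.}
Consider the band $\sqrt q\le\langle y,u\rangle\le\sqrt q+1/N$. The density of $\langle y,u\rangle$ at $t$ is at least $c\sqrt N(1-t^2)^{(N-3)/2}$, so the band has measure at least $cN^{-1/2}e^{-N\ell/2}$. A point of the band whose component orthogonal to $u$ has direction $v$ is within $O(1/N)$ of $y_v=\sqrt q\,u+\sqrt{1-q}\,v$. By (i), replacing it with $y_v$ changes $\beta\sqrt Nf$ by $O(1)$. By \eqref{eq:expand},
\[
\beta\sqrt Nf(y_v)=\beta\sqrt Nq^{p/2}f(u)+g_u(v)\ge\beta q^{p/2}(NE-\Delta)+g_u(v).
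\]
The direction $v$ is uniform and independent of $\langle y,u\rangle$. Combining these facts with Step~1,
\[
\calW_{\beta,\rho}(\sigma)\ge cN^{-1/2}\exp\Big(N\Big[-\frac\ell2+\beta q^{p/2}E-\frac{\beta^2-\kappa}2\Big]-\beta q^{p/2}\Delta\Big)Z_u.
\]
The square bracket vanishes by \eqref{eq:identities}. Since $Z_u\ge e^{-\Delta}$ by (iv), and $cN^{-1/2}\ge e^{-\Delta}$, the right side is at least $e^{-C_1\Delta}$.
\end{proof}

\section{Near ground states reveal the spike. Proof of the reductions}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Fix $\rho'\in(\rho,\sqrt q)$, and let $\epsilon_0\le\epsilon_1$, where $\epsilon_1$ is given by Theorem~\ref{thm:weight} for $\rho'$. The output of the algorithm on pure noise then satisfies
\[
\E\calW_{\lambda_p,\rho'}(\sigma)\ge(e^{-\Delta}-e^{-2\Delta})e^{-C_1\Delta}\ge e^{-(C_1+2)\Delta}.
\]

We set aside part of the signal in order to select from the list. Fix $\alpha\in(\lambda_p/\lambda,1)$, draw an independent copy $Z$ of $A$, and put
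\[
Y_1=\alpha Y+\sqrt{1-\alpha^2}Z,\qquad Y_2=\sqrt{1-\alpha^2}Y-\alpha Z.
\]
Under $\pr_{\lambda,x}$ these tensors are independent, with laws $\pr_{\lambda_1,x}$ and $\pr_{\lambda_2,x}$, where $\lambda_1=\alpha\lambda>\lambda_p$ and $\lambda_2=\sqrt{1-\alpha^2}\lambda$. Under $\pr_0$ they are independent copies of $A$. Apply Proposition~\ref{prop:list} to $Y_1$ with $\beta=\lambda_p$. This gives a list of size $L\le e^{C_2\Delta}$, where $C_2$ depends only on $p$ and $\lambda_1$. Under $\pr_{\lambda,x}$ the list contains w.h.p.\ a point whose overlap with $x$ is at least $\rho'$. Let $\hat x$ maximize $Y_2$ over the list. The total time is $L(T+N^{O(1)})\le Te^{C\Delta}$.

Put $d=\lambda_2\min(\rho'^p-\rho^p,\rho^p)/3$, and decrease $\epsilon_0$ so that $L\le e^{d^2N/4}$. The noise part of $Y_2$ is independent of the list. With probability at least $1-2e^{-d^2N/4}$, it is therefore at most $dN$ in absolute value at every point of the list. By \eqref{eq:LR}, w.h.p.\ under $\pr_{\lambda,x}$,
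\[
\lambda_2R(\hat x,x)^p+d\ \ge\ Y_2(\hat x)/N\ \ge\ \lambda_2\rho'^p-d.
\]
This gives $R(\hat x,x)^p\ge\rho^p$ and $Y_2(\hat x)\ge2dN$. The test accepts when $Y_2(\hat x)>dN$. Under $\pr_0$ this has probability at most $2e^{-d^2N/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
On the cube, $\calW_{u,1}(\sigma)=2^{-N}\exp(uA(\sigma)-u^2N/2)$. Hence
\[
\E\calW_{u,1}(\sigma)\ge\exp\big(-N(\log2-u^2/2)-o(N)\big).
\]
Apply Proposition~\ref{prop:list} with $\beta=u$, overlap $1$, and $r$ close enough to $1-u^2/\lambda^2$. In time $Te^{cN}$ we obtain a list which w.h.p.\ contains $x$ itself, and we find the maximizer $\hat x$ of $Y$ over the list. W.h.p.\ we also have $A(x)\ge-N^{2/3}$ and $\max_{\calB_N}A\le\lambda_\infty N$. In that case
\[
\lambda NR(\hat x,x)^p+\lambda_\infty N\ge Y(\hat x)\ge Y(x)\ge\lambda N-N^{2/3},
\]
and so $R(\hat x,x)^p\ge1-\lambda_\infty/\lambda-o(1)\ge\rho^p$.
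\end{proof}

\section{Hardness from hypergraphic planted clique}\label{sec:clique}
We now prove Corollary~\ref{cor:main}(a). The passage from hypergraphs to Gaussian tensors uses rejection kernels and cloning \cite{MW15,BBH18}. It also uses the idea of Brennan and Bresler~\cite{BB20} of guessing a few clique vertices to fill in the diagonal entries. We give the details, since we need the plain form of the conjecture.

Suppose that an algorithm as in (a) exists. By Theorem~\ref{thm:GS}, it satisfies the hypothesis of Theorem~\ref{thm:sphere} with $\Delta=O(\log N)$. We thus obtain a polynomial time test for $\lambda=\lambda_p+1$ whose probability of false acceptance is at most $e^{-cN}$. Let the clique size be $k=\lceil n^\alpha\rceil$, with any $\alpha\in(1/p,1)$.

Put $\mu=1/\log n$, and let $\nu_0$ and $\nu_1$ be the densities of $\mathcal N(0,1)$ and $\mathcal N(\mu,1)$. The set $\{\nu_1\le\frac32\nu_0\}$ has $\nu_1$-probability at least $1-e^{-c\log^2n}$. Let $\nu_1'$ be $\nu_1$ conditioned on this set, so that $\nu_1'\le2\nu_0$. Replace each present hyperedge by a sample from $\nu_1'$, and each absent one by a sample from $2\nu_0-\nu_1'$. Both can be drawn by rejection sampling in polynomial time, with error $n^{-\omega(1)}$. Up to a total variation error $n^{-\omega(1)}$, we now have independent variables which are $\mathcal N(\mu,1)$ inside the clique and $\mathcal N(0,1)$ elsewhere.

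Let $J=p^p$. To each variable append $J-1$ fresh standard Gaussians, and apply an orthogonal matrix whose first column is $(1,\ldots,1)/\sqrt J$. Each hyperedge now carries $J$ independent variables of variance one. Their mean is $\mu'=\mu/\sqrt J$ inside the clique and $0$ elsewhere.

For each sequence of distinct vertices $a_1,\ldots,a_{p-1}$, build a tensor on the remaining $N=n-p+1$ vertices as follows. If $(i_1,\ldots,i_p)$ has $j$ distinct indices, its entry is an unused variable of the hyperedge
\[
\{i_1,\ldots,i_p\}\cup\{a_1,\ldots,a_{p-j}\},
\]
divided by $N^{(p-1)/2}$. In one tensor no hyperedge is needed more than $J$ times.

Under the null hypothesis each of these tensors has law $\pr_0$. Under the alternative, suppose that all the $a_i$ lie in the clique, and let $S$ be the set of its other $k'=k-p+1$ vertices. The tensor then has law $\pr_{\lambda',x}$, where
\[
x=\sqrt{N/k'}\,\mathbf 1_S\in\calS_N,\qquad\lambda'=\mu'(k')^{p/2}N^{-1/2}\to\infty.
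\]
Replace each tensor $Y$ by $\theta Y+\sqrt{1-\theta^2}Z$, with $\theta=\lambda/\lambda'$ and fresh noise $Z$, and run the test. Report a clique if the test accepts for at least one of the at most $n^{p-1}$ sequences. Under the null hypothesis this has probability at most $n^{p-1}e^{-cN}+o(1)$. Under the alternative it happens w.h.p. This contradicts Conjecture~\ref{conj:HPC}.\qed

\section{Converse reductions. Equality of the exponents}\label{sec:converse}
In this section we prove Theorem~\ref{thm:equiv}. We will show that a recovery algorithm, run on pure noise, finds a near ground state with probability $e^{-\iota N}$ for a small $\iota$. The next lemma raises this probability to one.

\begin{lemma}\label{lem:boost}
For each $\epsilon>0$ there is $C_\epsilon$ with the following property. Suppose that $0<\iota<1/(2C_\epsilon)$ and that an algorithm with running time $T$ returns $\sigma\in\calX_N$ with $\pr(A(\sigma)\ge uN)\ge e^{-\iota N-o(N)}$. Then in time $Te^{C_\epsilon\iota N}$ one can find w.h.p.\ a point of $\calX_N$ with energy at least $(u-\epsilon)N$. On the cube, $C_\epsilon$ does not depend on $p$.
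\end{lemma}

\begin{proof}
We have $\pr(\max_{\calX_N}|A|>KN)\le e^{-N}$. On the cube a union bound allows $K=2$ for every $p$. Choose $\theta\in(0,1)$ with $K\sqrt{2-2\theta}\le\epsilon$, and put $r=(1-\theta^2)/2$ and $C_\epsilon=3/r$. Run the algorithm on $A_j=\theta A+\sqrt{1-\theta^2}Z_j$ for $j\le L=\lceil e^{2\iota N/r}\rceil$, and keep the output with the largest value of $A$. By Lemma~\ref{lem:amplify}, w.h.p.\ some output $\sigma_j$ has $A_j(\sigma_j)\ge uN$. Each difference $A_j-A$ has the law of $\sqrt{2-2\theta}\,A$, and $L\le e^{N/2}$. Hence w.h.p.\ $\max_{\calX_N}|A_j-A|\le\epsilon N$ for all $j$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:equiv-sphere}]
Fix $\lambda>\lambda_p$ and $\rho<\sqrt q$. For small $\epsilon$, Theorem~\ref{thm:sphere} with $\Delta=\epsilon E_pN$ gives
\[
\rec_p^{\calS}(\lambda,\rho)\le\opt_p^{\calS}(\epsilon)+CE_p\epsilon.
\]
Letting $\epsilon\to0$ shows that the right side of \eqref{eq:equiv-sphere} is at most the left side.

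For the opposite inequality fix $\epsilon\in(0,1)$ and put $\epsilon'=\epsilon E_p/2$. Let $\hat x$ be the output of a $(\lambda,\rho)$-recovery algorithm. Take $x$ uniform, and write $\pr_\lambda$ for the resulting law of $Y$. We claim that if $\lambda-\lambda_p$ and $\sqrt q-\rho$ are small enough, then
\begin{equation}\label{eq:claim}
\pr_\lambda\big(Y(\hat x)\ge(E_p-\epsilon')N\big)\ge1/2 .
\end{equation}

Let $\sigma^*$ maximize $Y$. A maximizer of $A$ is independent of $x$, and so has overlap $o(1)$ with it. Thus $Y(\sigma^*)\ge\max A-o(N)=NE_p-o(N)$ w.h.p. By \eqref{eq:LR} this forces $R(\sigma^*,x)^p\ge-o(1)$, and Theorem~\ref{thm:JLM} then gives $R(\sigma^*,x)^p\to q_*(\lambda)^{p/2}\ge\rho^p$. So for both $\tau=\hat x$ and $\tau=\sigma^*$, the unit tensor $U_\tau=(\tau/\sqrt N)^{\otimes p}$ satisfies
\[
\E\langle M,U_\tau\rangle=\E R(\tau,x)^p\ge\rho^p-o(1).
\]
By Theorem~\ref{thm:JLM} again, $\E\norm{M-\rho^pU_\tau}_2^2\le q_*(\lambda)^p-\rho^{2p}+o(1)$. The triangle inequality now gives
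\[
2\,\E\big[1-R(\hat x,\sigma^*)^p\big]=\E\norm{U_{\hat x}-U_{\sigma^*}}_2^2\le4\big(q_*(\lambda)^p\rho^{-2p}-1\big)+o(1).
\]
The main term on the right tends to zero as $\lambda\downarrow\lambda_p$ and $\rho\uparrow\sqrt q$. Hence $\norm{\hat x-\sigma^*}_2/\sqrt N$ is as small as we wish with probability at least $3/4$, after a change of sign of $\sigma^*$ if $p$ is even. By \eqref{eq:lip}, $Y$ is w.h.p.\ Lipschitz on $\calS_N$ with constant $p(K+\lambda)\sqrt N$. This proves \eqref{eq:claim}.

Let $D(\lambda)$ be the relative entropy of $\pr_\lambda$ with respect to $\pr_0$. The mutual information between $x$ and $Y$ is $\lambda^2N/2-D(\lambda)$. The I-MMSE identity~\cite{GSV05} therefore reads
\[
\frac{dD}{d(\lambda^2)}=\frac N2\,\E\norm M_2^2.
\]
We have $\norm M_2\le1$, and $\E\norm M_2^2\to0$ below $\lambda_p$. Hence $D(\lambda)\le(\lambda^2-\lambda_p^2)N/2+o(N)$. For any event $\calE$, which may involve the randomness of the algorithm, the data processing inequality gives $D(\lambda)\ge\pr_\lambda(\calE)\log(1/\pr_0(\calE))-\log2$. Applying this to \eqref{eq:claim}, we find that on pure noise
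\[
\pr_0\big(A(\hat x)\ge(E_p-\epsilon')N\big)\ge\exp\big(-(\lambda^2-\lambda_p^2)N-o(N)\big).
\]
Lemma~\ref{lem:boost} yields $\opt_p^{\calS}(\epsilon)\le\rec_p^{\calS}(\lambda,\rho)+C_{\epsilon'}(\lambda^2-\lambda_p^2)$. Letting $\lambda\downarrow\lambda_p$ completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:equiv-cube}]
Fix $\lambda>\lambda_\infty$ and $\rho<1$. For large $p$ we have $\rho^p<1-\lambda_\infty/\lambda$, and Theorem~\ref{thm:cube} gives
\[
\rec_p^{\calB}(\lambda,\rho)\le\opt_p^{\calB}(\epsilon)+\frac{\log2-(1-\epsilon)^2\eta_p^2/2}{1-\lambda_\infty^2/\lambda^2}.
\]
By \eqref{eq:REM}, the last term vanishes when we let $p\to\infty$ and then $\epsilon\to0$. So the right side of \eqref{eq:equiv-cube} is at most the left side.

Conversely, let $\hat x$ be the output of a $(\lambda,\rho)$-recovery algorithm. Draw $\sigma$ uniformly from $\{y\in\calB_N:|R(y,\hat x)|\ge\rho\}$. This set has at most $2e^{Ns(\rho)}$ points, where $s(\rho)$ is the entropy of a Bernoulli variable with mean $(1-\rho)/2$. Hence, for every $x$,
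\[
\pr_{\lambda,x}\big(\sigma=x,\ |Y(x)-\lambda N|\le N^{2/3}\big)\ge e^{-Ns(\rho)}/4 .
\]
On this event the density in \eqref{eq:LR} is at most $\exp(\lambda^2N/2+\lambda N^{2/3})$. The events for different $x$ are disjoint. Changing the measure to $\pr_0$ and summing over $x$, we obtain
\[
\pr_0\big(A(\sigma)\ge\lambda_\infty N\big)\ge e^{-\iota N-o(N)},\qquad\iota=\lambda^2/2-\log2+s(\rho).
\]
The number $\iota$ does not depend on $p$, and it tends to zero as $\lambda\downarrow\lambda_\infty$ and $\rho\uparrow1$. Since $\eta_p\le\lambda_\infty$, Lemma~\ref{lem:boost} gives, for small $\iota$ and all $p$,
\[
\opt_p^{\calB}(\epsilon)\le\rec_p^{\calB}(\lambda,\rho)+C_{\epsilon\lambda_\infty}\iota.
\]
Let $p\to\infty$ and then $\iota\to0$.
\end{proof}

\section{Some open questions}\label{sec:open}
The main remaining question is whether hardness extends down to $\mathsf{ALG}$ under a standard assumption. Our reductions pay roughly for the number of well separated solutions at the target energy, which is exponentially large at any fixed distance from the ground state. Reaching $\mathsf{ALG}$ seems to require a way of using a solution that is unrelated to the spike.

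On the cube, it would be desirable to remove the loss $\log2-\eta_p^2/2$ for each fixed $p$. The exact cancellation on the sphere reflects the fact that the ground state is also the center of a dominant state at the critical temperature. We do not expect this for Ising spins, so a different planted model may be needed. The same issue arises for mixed spherical models with an overlap gap. It stands between our results and the general conjecture of~\cite{GJ21} that the OGP implies hardness in spin glasses.

Finally, Conjecture~\ref{conj:HPC} excludes only an additive error of order $\log N$. Theorem~\ref{thm:equiv} shows that our exponential assumption is needed for an exponential lower bound. It leaves open whether a polynomial time approximation scheme can be ruled out under a polynomial assumption.

\end{document}
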